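\documentclass[10pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm}
\usepackage[leqno]{amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{furtherremarks}{Further remarks}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ep}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Jensen's theorem and nonnegative sources]{Jensen's comparison theorem fails for a nonnegative source with a single zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jensen's comparison theorem for the infinity Laplacian is known to extend to strictly positive right-hand sides. We show that it does not extend to nonnegative ones. In every dimension $n\ge2$, for both the normalized and the unnormalized equation, there is a smooth $f\ge0$ with a single zero for which the Dirichlet problem in a ball has a continuum of solutions.
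\end{abstract}

\maketitle

This article settles whether Jensen's theorem survives the addition of a nonnegative source. We consider
\begin{equation}\label{eq:pde}
\A u:=-|Du|^{\gamma-3}\Delta_\infty u=f,\qquad \Delta_\infty u:=\sum_{i,j=1}^n u_{x_ix_j}u_{x_i}u_{x_j},
\end{equation}
where $\gamma=1$ (the normalized equation) or $\gamma=3$. For $f\equiv0$, comparison is due to Jensen \cite{J}, and a short proof was found by Armstrong and Smart \cite{AS1}. For $f>0$ it is due to Peres, Schramm, Sheffield and Wilson \cite{PSSW} and to Lu and Wang \cite{LW1,LW2}. It can fail if $f$ changes sign \cite{PSSW,LW1}. The case $f\ge0$, which would contain both positive results, has remained open; see for instance \cite{F}. The closest results point in opposite directions. Comparison holds for $f\ge0$ in the finite difference version of \eqref{eq:pde} studied in \cite{AS2}, while tug-of-war on an infinite graph may have no value if $f>0$ and $\inf f=0$ \cite{PSSW}.

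We prove that the extension is false for every $n\ge2$ and both values of $\gamma$. It fails in the unit ball, with zero boundary data, for an $f\in C^\infty$ which is positive except at the origin. The formal statement is the Main Theorem at the end of the article.

All differential inequalities are meant in the viscosity sense. If $\gamma=1$ and a test function has zero gradient, then $-\A$ is read as the largest eigenvalue of its Hessian for subsolutions, and as the smallest for supersolutions.

\begin{definition}
A function $v$ is a \emph{supersolution for $f$ with margin $\mu>0$} if every smooth $\varphi$ touching $v$ from below satisfies, at the point of contact,
\[
\A\varphi\ge f\qquad\text{and}\qquad \max\{\A\varphi-f,\ |D\varphi|\}\ge\mu .
\]
We call $(u,v,f)$ a \emph{triple of size at most $K$} if the three functions are locally $K$-Lipschitz, $0\le f\le K$, $\A u\le f$, and $v$ is a supersolution for $f$ with margin $1/K$.
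\end{definition}

Besides comparison with cones and Harnack's inequality (see \cite{L}), we rely on the following results.

\begin{thm}\label{thm:known}
Let $\Omega$ be a bounded domain.
\begin{enumerate}
\item[(a)] \textup{(\cite{J}; see also \cite{L}, \cite[\S3]{LL})} Comparison holds for $f\equiv0$, and $L$-Lipschitz boundary data have an $L$-Lipschitz infinity harmonic extension $w$. For each $\delta>0$ there is an $(L+\delta)$-Lipschitz function $\hat w$ with $w\le\hat w\le w+C\delta\diam\Omega$ and $\min\{|D\hat w|-\delta,-\Delta_\infty\hat w\}\ge0$.
\item[(b)] \textup{(\cite{ES})} There are $\alpha_0>0$ and $C$ such that $\|w\|_{C^{1,\alpha_0}(B_{1/2})}\le C\|w\|_{L^\infty(B_1)}$ for all infinity harmonic $w$ in $B_1\subseteq\R^2$.
\item[(c)] \textup{(\cite{SWY})} If $w$ is continuous near $0\in\R^2$ and infinity harmonic away from $0$, then either $w$ is infinity harmonic at $0$ as well, or $w(z)=w(0)+c|z|+o(|z|)$ with $c\neq0$.
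\item[(d)] \textup{(\cite{AS2,BM,LW1,LW2})} Let $\Omega$ be a punctured ball, and let $f$ be bounded, continuous and positive in $\Omega$. Then comparison holds for \eqref{eq:pde}, and the Dirichlet problem is solvable for continuous data.
\end{enumerate}
\end{thm}

We also use (a) in a flat cylinder, where its proofs are unchanged. The function $\hat w$ is a supersolution for $0$ with margin $\delta$.

Until the last proof we work in the plane, with points $z=x+iy$. The letters $C,c$ denote universal positive constants, and $C_h,c_h$ may depend on a small parameter $h$. A maximum of several functions is a subsolution at a point as soon as one function attaining the maximum is. The same holds for minima of supersolutions, including the margin. We use two identities, which pass to viscosity inequalities through test functions. For $g'>0$ and for holomorphic $\Psi$ with $\Psi'\ne0$,
\begin{gather}
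\A(g(w))=(g')^\gamma\A w-(g')^{\gamma-1}g''|Dw|^{\gamma+1},\label{eq:chain}\\
\big|\A(w\circ\Psi)-|\Psi'|^{\gamma+1}(\A w)\circ\Psi\big|\le|\Psi'|^{\gamma-1}|\Psi''|\,|Dw|^\gamma\circ\Psi.\label{eq:conf}
\end{gather}

The counterexample consists of a subsolution $u$ and a supersolution $v$ which rise toward the origin. The subsolution is the steeper one, and both slopes tend to zero. To arrange this we build periodic patterns that halve the slope of $v$ while changing the ratio of the slopes very little. Each pattern is made from earlier, less efficient ones.

Our first two lemmas show that the inequality for $u$ can be ignored wherever $u$ is less steep than $v$. Fix a smooth radial $f_1\ge0$, supported in the unit disc, with $f_1(0)>0$ and $\gamma\int_0^1f_1(\rho)\,d\rho=1$. Let $\Gamma_1$ be the radial function with $(-\Gamma_1'(\rho))^\gamma=\gamma\int_0^\rho f_1$ and $\Gamma_1(1)=-1$. Put $\Gamma_r=r\Gamma_1(\cdot/r)$ and $f_r=r^{-1}f_1(\cdot/r)$. Then $\A\Gamma_r=f_r$. Moreover $\Gamma_r=-|z|$ outside $B_r$, and $-r\le\Gamma_r\le-|z|$ in $B_r$.

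\begin{lem}\label{lem:peak}
Let $\varphi$ be smooth on a closed disc $\bar B$ centered at $0$, with $\varphi(0)=0$ and $\Delta_\infty\varphi<0$, and let $0<\delta<|D\varphi(0)|$. There is $\ep>0$ such that, for every small $r$, some Lipschitz supersolution $T$ for $\delta^\gamma f_r$ in $B$, with positive margin, satisfies
\[
T\ge\varphi+\ep\ \text{ on }\partial B,\qquad T\le-\ep\ \text{ in }B_r.
\]
\end{lem}

\begin{proof}
Let $w$ be infinity harmonic in $B\setminus\{0\}$ and equal to $\varphi$ on $\partial B\cup\{0\}$. Then $w\le\varphi$, so $\varphi$ touches $w$ from above at $0$ and the singularity is not removable. By Theorem~\ref{thm:known}(c), $w=-c|z|+o(|z|)$ with $c\ge|D\varphi(0)|$. Choose $\delta'\in(\delta,c)$, and then $r_0,\ep>0$ with $w\le-\delta'r_0-4\ep$ on $\partial B_{r_0}$. Take $\hat w$ as in Theorem~\ref{thm:known}(a) with $w\le\hat w\le w+\ep$, and set
\[
T=\min\{\hat w+\ep,\ \delta'\Gamma_r-\ep\}\ \text{ in }B_{r_0},\qquad T=\hat w+\ep\ \text{ elsewhere}.
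\]
The first entry is the smaller on $\partial B_{r_0}$. For small $r$ the second is the smaller on $\bar B_r$. Since $\delta'>\delta$, the function $\delta'\Gamma_r$ is a supersolution for $\delta^\gamma f_r$ with positive margin.
\end{proof}

\begin{lem}\label{lem:free}
Suppose that $(u,v,f)$, defined on a flat cylinder, has all the properties of a triple, except that $\A u\le f$ may fail on a compact set $E$. Assume that near each $z\in E$ the function $v$ is smooth, $\Delta_\infty v<0$, and $u\ge u(z)-\delta|\cdot-z|$ for some $\delta<|Dv(z)|$. Then $(u,v,f)$ can be made into a triple by changes in an arbitrarily small neighborhood of $E$.
\end{lem}

\begin{proof}
For $z\in E$ take $\delta_z\in(\delta,|Dv(z)|)$. If $\ep_z>0$ is small, the cone $c_z=u(z)+\ep_z-\delta_z|\cdot-z|$ lies below $u$ on the boundary of a small disc centered at $z$. Let $O_z$ be the part of this disc where $c_z>u$. Cover $E$ by finitely many $O_{z_i}$, and choose disjoint closed discs $\bar B_i\subseteq O_{z_i}$ centered at the $z_i$. Multiply $f$ by a cutoff which vanishes on each $\bar B_i$ and equals $1$ outside $\bigcup O_{z_i}$.

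Let $T_i$ be given by Lemma~\ref{lem:peak} for $v-v(z_i)$ and $\delta_{z_i}$ on $B_i$, with $r$ small. Replace $v$ by $\min\{v,v(z_i)+T_i\}$ in $B_i$, and add $\delta_{z_i}^\gamma f_r(\cdot-z_i)$ to $f$. Replace $-|\cdot-z_i|$ by $\Gamma_r(\cdot-z_i)$ in $c_{z_i}$, and then replace $u$ by its maximum with these functions on their discs. The result is a triple.
\end{proof}

\begin{definition}
A \emph{layer} is a triple on $\R^2$, $1$-periodic in $y$, such that on each of the sets $\{x\le-K\}$ and $\{x\ge K\}$ we have $f=0$ and $u,v$ are affine functions of $x$. It has \emph{type} $(a,b)\to(a',b')$ if $(u_x,v_x)$ equals $(a,b)$ on the left and $(a',b')$ on the right. It has \emph{size at most} $K$ if the triple does and the four slopes have modulus at least $1/K$. It is \emph{symmetric} if $u,v,f$ are even in $y$ near the line $y=0$.

A \emph{ridge} of \emph{ratio} $N$ and \emph{depth} $\kappa>0$ is a layer of type $(N,1)\to(-\kappa',-\kappa)$ with $\kappa'>0$.
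\end{definition}

We may multiply $(u,v,f)$ by $(\lambda\lambda',\lambda,\lambda^\gamma)$ for any $\lambda>0$ and $0<\lambda'\le1$. We may also \emph{stack} layers from left to right when their slopes match, after translating them and adding constants. Stacking $j$ layers of size at most $K$, multiplied with $\lambda\in[\lambda_0,1]$ and $\lambda'\in[\frac12,1]$, gives size at most $CjK\lambda_0^{-3}$.

For every $M\ge1$ there is a layer of type
\begin{equation}\label{eq:basic}
(M,1)\to(-M,-3M).
\end{equation}
Indeed, let $f(x)$ be smooth, positive exactly on $(0,1)$, with $\gamma\int f=M^\gamma$. Set
\[
(u')^\gamma=M^\gamma-\gamma\int_0^xf,\qquad (v')^\gamma=1-(2^\gamma+M^{-\gamma})\,\gamma\int_0^xf .
\]
The slopes at $x=1$ are $(0,-2M)$. Let $v'$ decrease smoothly to $-3M$ on $[2,4]$ with $v''(3)<0$, let $u'$ jump to $-M$ at $x=3$, and apply Lemma~\ref{lem:free}.

The next lemma gives ridges whose depth is much smaller than $N-1$. It will start our induction.

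\begin{lem}\label{lem:seed}
For all small $h>0$ there is a ridge of ratio $1+h$ and depth at most $C\exp(-h^{-1/5})$.
\end{lem}

\begin{proof}
We use coordinates $(s,y)$, and rotate and rescale at the end. Put
\[
H(t)=\int_0^t\frac{\tau^2\,d\tau}{(1+\tau^2)^2},\qquad G(t)=\int_0^t\tau^2(1+\tau^2)^{(\gamma-3)/2}\,d\tau .
\]
If $w$ is a positive multiple of $-e^{-\lambda(s+\phi(y))}$ and $\phi'=\theta$, then by \eqref{eq:chain}
\begin{equation}\label{eq:sep}
\frac{\A w}{w_s^\gamma}=\lambda(1+\theta^2)^{\frac{\gamma+1}2}-G(\theta)'=(1+\theta^2)^{\frac{\gamma+1}2}\big(\lambda-H(\theta)'\big).
\end{equation}

\step{Step 1: the supersolution.} Let $a=h^{1/4}$, $y_0=H(-a)$ and $y_1=H(1)$. Let $J_1=[y_0,y_1]$ be followed by closed intervals $J_2,J_3$ of length $h^2$, and let $P$ be the total length. Choose a smooth $P$-periodic $\theta$ with values in $[-2a,\frac32]$ such that
\[
H(\theta)'<1,\qquad|\theta-H^{-1}|\le h^2\ \text{ on }J_1,\qquad|\theta+a|\le h^2\ \text{ on }J_3,
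\]
and $|\theta'|\le C$ on $J_0=[y_1/4,3y_1/4]$. For example, solve $\theta'=(1+\theta^2)^2/(\theta^2+\nu)$ on $J_1$ with $\theta(y_0)=-a$ and $\nu$ tiny, and let $\theta$ fall back on $J_2$.

Let $\bar\theta>0$ be the mean of $\theta$, and let $\phi'=\theta$. Let $\chi'\ge0$ be $P$-periodic with mean $\bar\theta$, supported inside the translates of $J_0$, with $\chi'$ and $\chi''$ bounded by $C$. Normalize $\phi(0)=\chi(0)=0$. The functions
\[
\ell=s+\bar\theta y,\qquad\xi=s+\chi(y),\qquad\varphi=s+\phi(y)
\]
differ by at most $C$. They are invariant under $(s,y)\mapsto(s-\bar\theta P,y+P)$, as is everything below.

Let $S$ be a large constant. Let $\beta$ increase smoothly from $0$ to $1$ on $[0,S/2]$, with $\beta'\le4/S$, and put
\[
\zeta=\ell+\beta(\ell+2S)(\xi-\ell),\qquad\psi=\zeta+\beta(\xi+S)(\varphi-\xi).
\]
Then $\psi=\zeta=\ell$ where $\ell\le-2S$, and $\psi=\varphi$ where $\xi\ge-S/2$. Also $D\psi\cdot D\zeta\ge\frac12$. The first and second derivatives of $\zeta$ and $\psi$ are bounded uniformly in $h$, except for $\psi_{yy}$ at points where $\beta=\beta(\xi+S)\ne0$ and $y\notin J_0+P\Z$. At such points $\zeta_y=0$, $\psi_y=\beta\theta$ and $\psi_{yy}=\beta\theta'$. Since $\theta^2\theta'\le C$, we conclude that
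\begin{equation}\label{eq:psi}
\Delta_\infty\psi\le C,\qquad|D^2\psi\,D\zeta|\le C.
\end{equation}

Let $v=g(\psi)$, where $g$ is a fixed smooth, increasing, concave function chosen as follows. It equals $-e^{-t}$ for $t\ge0$ and is affine for $t\le-4S$. It satisfies $-g''\ge g'$ on $[-1,0]$, and $-g''\ge\Lambda g'$ on $[-3S,-1]$ for a large constant $\Lambda$. By \eqref{eq:chain}, \eqref{eq:sep} and \eqref{eq:psi}, we have $Dv\neq0$ and $\A v\ge0$, with $\A v>0$ where $\varphi\ge0$.

\step{Step 2: the subsolution on the left.} Let $u_-=v+hZ(\zeta)$. Here $Z$ is a fixed smooth, increasing, convex function with $Z=g$ on $(-\infty,-6S]$ and $Z''\ge\Lambda'Z'$ on $[-5S,S]$. Where $\ell\le-4S$, the function $u_-$ is convex in $\ell$, so $\A u_-\le0$. Where $-5S\le\zeta\le S$, \eqref{eq:psi} gives for small $h$
\begin{align*}
\Delta_\infty u_--\Delta_\infty v&=hD^2(Z(\zeta))(Du_-,Du_-)+hZ'D^2v(D\zeta,Du_-+Dv)\\
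&\ge h(cZ''-CZ').
\end{align*}
This is positive if $\Lambda'$ is a large constant. Since $|Du_-|\ge|Dv|$ and $\A v\ge0$, it follows that $\A u_-\le\A v$ in $\{\zeta\le S\}$.

\step{Step 3: the subsolution in the middle.} Let $C_0\ge1$ be a constant exceeding $4|Z(\zeta)|$ on $\{0\le\varphi\le1\}$. Put $R=1+2C_0h$ and $m=4C_0h^{5/4}$. For $0\le1-\lambda\le Cm$, define a continuous $P$-periodic function $\vartheta$ by
\[
H(\vartheta)=\lambda y+m\ \text{ on }J_1,\qquad G(\vartheta)'=R^{-\gamma}G(\theta)'+25\ \text{ on }J_2,
\]
and by affine interpolation on $J_3$. On $J_2$ we have
\[
G(\vartheta)=G(\theta)+(1-R^{-\gamma})\big(G(1)-G(\theta)\big)+O(m).
\]
Hence $|\vartheta|\le2$, and $\vartheta+a$ is comparable to $h/a^2=h^{1/2}$ at the right end of $J_2$. On the other hand, $\vartheta(y_0)+a=(1+o(1))m/a^2$, which is of order $h^{3/4}$. So on $J_3$ we have $\vartheta(y_0)\le\vartheta<0$ and $\theta^2-\vartheta^2\ge(8C_0+o(1))h$. Therefore
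\begin{equation}\label{eq:valve}
R^2(1+\vartheta^2)<1+\theta^2\quad\text{on }J_3.
\end{equation}

The substitution $y\mapsto\lambda y+m$ in $\int_{J_1}\vartheta$ shows that
\[
\int_0^P(\vartheta-\theta)=m-(1-\lambda)\int_0^1H+o(m),\qquad\int_0^P|\vartheta-\theta|=O(m).
\]
By continuity we can fix $\lambda=1-O(m)$ so that the first integral vanishes. Then $\vartheta$ has a primitive $\tilde\phi$ such that $\tilde\phi-\phi$ is periodic and $O(m)$. Put
\[
u_0=-(1+C_0h)e^{-\lambda(s+\tilde\phi(y))},\qquad L=h^{-1/5}.
\]
Since $mL=o(h)$, both $u_0/v$ and $(u_0)_s/v_s$ equal $1+C_0h+o(h)\le R$ in $\{0\le\varphi\le2L\}$. In this region, \eqref{eq:valve} gives $|Du_0|<|Dv|$ when $y\in J_3+P\Z$.

We claim that $\A u_0\le\A v$ in the rest of the region. Write $F=\A v/v_s^\gamma>0$. By the definition of $\vartheta$, on $J_1$ and on $J_2$ we have
\begin{equation}\label{eq:F}
\lambda(1+\vartheta^2)^{(\gamma+1)/2}-G(\vartheta)'\le R^{-\gamma}F.
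\end{equation}
By \eqref{eq:sep} this proves the claim where $\vartheta\ne0$, since $u_0$ is $C^{1,1}$ there. At a zero of $\vartheta$, a test function touching $u_0$ from above has gradient along the $s$-axis. So $\A$ of it is at most $\lambda(u_0)_s^\gamma$, which suffices if $\lambda\le R^{-\gamma}F$. In the opposite case \eqref{eq:F} gives $G(\vartheta)'>0$. Then $u_0$ has a convex singularity of order $\frac43$ in $y$, and no such test function exists.

\step{Step 4: gluing.} We have $u_--v=hZ(\zeta)$ and $u_0-v=-C_0he^{-\varphi}+o(h)$. By the choice of $C_0$, the function $u_1=u_0+\frac12(1+e^{-1})C_0h$ lies below $u_-$ on $\{\varphi=0\}$ and above it on $\{\varphi=1\}$. Let $u$ be $u_-$, $\max\{u_-,u_1\}$ and $u_1$ in the three resulting regions.

Beyond $\{\varphi=L\}$, the function $u_1$ varies by at most $2e^{-L}$. So within a slab of bounded width we can pass, by a maximum, from $u_1$ to an affine function of $\ell$ with slope $Ce^{-L}$. Let $f=\A v$ up to the end of that slab, and cut $f$ off in the next slab of unit width. In a further slab of unit width pass, by a minimum, from $v$ to an affine function of $\ell$ with slope $ce^{-L}$.

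Now apply Lemma~\ref{lem:free}, with $E$ the set where $u=u_1$ and $y\in J_3+P\Z$. After normalizing, we have a layer of type $(1+h,1)\to(Mb,b)$ with $1\le M\le C$ and $0<b\le Ce^{-L}$. Stack it with $b$ times the layer \eqref{eq:basic}.
\end{proof}

A layer can be wrapped around a circle at a polynomial cost in size. From now on $d=d(z)=|z|-1$, and functions on the unit circle are extended to be constant along rays.

\begin{lem}\label{lem:bend}
Let $(U,V,F)$ be a layer of type $(a,b)\to(a',b')$ and size at most $K$, where $K\ge2$. Let $Q$ be a real trigonometric polynomial of degree at most $K$ with $1/K\le Q\le1$. Let $0<\omega<1$ and $0<r\le(\omega/K)^C$. Then there is a triple $(u,v,f)$ of size at most $r^{-C}$ in $\{|d|<2r\}$ such that $f=0$ for $|d|\ge\omega r$ and
\begin{equation}\label{eq:bend}
\begin{aligned}
|u+aQd|,\ |v+bQd|&\le\omega r\quad\text{for }d\ge0,\\
|u+a'Qd|,\ |v+b'Qd|&\le\omega r\quad\text{for }d\le0.
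\end{aligned}
\end{equation}
If $Q\equiv1$ and the layer is symmetric, then $u,v,f$ are even in $y$ near the $x$-axis.
\end{lem}

\begin{proof}
Regard $Q$ as a Laurent polynomial, and let $\Phi(z)=-\int_1^zQ(\zeta)\,d\zeta/\zeta$. For $|d|<2r$ we have
\[
\re\Phi=-Qd+O(K^Cr^2),\qquad\tfrac1{2K}\le|\Phi'|\le2,\qquad|\Phi''|\le K^C.
\]
The period of $\Phi$ around the circle is purely imaginary. Choose $\eta\in[r^2,2r^2]$ so that the period of $\Psi=\Phi/\eta$ is an even multiple of $i$. Then $|\re\Psi|\le X:=3r/\eta$.

Normalize $U(0)=V(0)=0$, so that $|U|,|V|\le2KX$ for $|x|\le X$. With $\ep=\omega/(40K)$, put
\[
G(t)=(1-\ep)t+\frac{\ep t^2}{4KX},\qquad g(t)=2t-G(t).
\]
Thus $1-2\ep\le G'\le1\le g'\le1+2\ep$ on the relevant range. Let $\mu=c\,\omega K^{-6}/X$. By \eqref{eq:chain}, in $\{|x|\le X\}$ we have
\[
\A G(U)\le F,\qquad\A g(V)\ge F+\mu,\qquad\A G(U)\le-\mu\ \text{ for }|x|>K.
\]
Let $\chi(x)$ be a cutoff equal to $1$ on $[-K,K]$ and to $0$ outside $[-K-1,K+1]$. Set
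\[
u=\eta\,G(U)\circ\Psi,\qquad v=\eta\,g(V)\circ\Psi,\qquad f=\eta^\gamma|\Psi'|^{\gamma+1}\big(F+\tfrac\mu3\chi\big)\circ\Psi .
\]
These functions are single valued. The error in \eqref{eq:conf}, divided by $|\Psi'|^{\gamma+1}$, is at most $\eta K^C$. This is at most $\mu/3$ by the bound on $r$. So $\A u\le f$ and $\A v\ge f+\frac\mu3\eta^\gamma|\Psi'|^{\gamma+1}$. The estimate \eqref{eq:bend} holds because $\eta|G(U)-U|$ and $\eta|g(V)-V|$ are at most $\omega r/3$, while the remaining errors are $O(K^Cr^2)$. The other assertions are read off from the formulas.
\end{proof}

Ridges will be wrapped around a disc on which two infinity harmonic functions vanish. Let $I$ be the closed unit disc in the cylinder $\R\times(\R/3\Z)$.

\begin{lem}\label{lem:family}
There are constants $\alpha,t_0,s_0>0$ and, for rational $s\ge s_0$, numbers $t_s\in[t_0,\frac12]$, functions $w_s$ on the cylinder and functions $q_s$ on $\partial I$ with the following properties. The function $w_s$ is $1$-Lipschitz, even in $y$, zero on $I$ and infinity harmonic off $I$, and $|w_s-\min\{x,t_sx\}|\le1$. Moreover $q_s\le1$, $\|q_s\|_{C^\alpha}\le C$, $\min q_s=e^{-s}$, and
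\begin{equation}\label{eq:bdry}
|w_s(z)+q_s(z_0)d(z)|\le C|z-z_0|^{1+\alpha}\qquad(z_0\in\partial I,\ z\notin I,\ |z-z_0|\le\tfrac14).
\end{equation}
As $s$ increases, $t_s$ and $w_s$ do not decrease and $q_s$ does not increase.
\end{lem}

\begin{proof}
For $X\ge4$ and $0\le t\le1$, let $w$ be infinity harmonic in $\{|x|<X\}\setminus I$, equal to $0$ on $I$, to $1-X$ at $x=-X$ and to $t(X-1)$ at $x=X$. It is $1$-Lipschitz, even in $y$, and continuous and nondecreasing in $t$. Comparison with affine functions gives $w\le\min\{x+1,t(x+1)\}$. Since $w\ge-\frac12$ at $x=0$, comparison on each side of this line gives $w\ge\min\{x,tx\}-1$.

To prove \eqref{eq:bdry} for $w$, fix $z_0\in\partial I$ and $r\le\frac14$. The tangent line at $z_0$ halves $B(z_0,r)$, and $|w|\le r^2$ on the diameter. On the outer semicircle take the data $\operatorname{sign}(w)(|w|-r^2)_+$, and extend them oddly to the whole circle. Their infinity harmonic extension $\tilde w$ is odd, so $|w-\tilde w|\le r^2$ in the outer half disc. Apply Theorem~\ref{thm:known}(b) to $\tilde w$, and put $\rho=r^{(2+\alpha_0)/(1+\alpha_0)}$. For small $r$ we obtain a number $q$ with
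\[
|w+qd|\le Cr^2=C\rho^{1+\alpha}\quad\text{in }B(z_0,\rho)\setminus I,\qquad\alpha=\frac{\alpha_0}{2+\alpha_0}.
\]
These numbers converge geometrically along dyadic $\rho$. This gives \eqref{eq:bdry} and the $C^\alpha$ bound. It also shows that $q$ depends continuously on $w$ under locally uniform convergence.

Thus $\min q$ is continuous and nonincreasing in $t$. For $t=1$ the function $w$ is odd in $x$, so $\min q\le0$. The function $4t-w$ is nonnegative in $\{x<3\}$, and at least $\frac14$ at $(-\frac54,0)$. By Harnack's inequality it is at least $c$ on $\{d=\frac14\}$. Hence for $t\le t_0:=c/8$ we have $w\le-c/2$ on this circle, and $q\ge2c$ by comparison with a cone. So for every large rational $s$ there is $t\in[t_0,1]$ with $\min q=e^{-s}$. Let $X\to\infty$ along a diagonal subsequence to obtain $t_s$, $w_s$ and $q_s$.

Finally, $w_s\le0$ near $I$, so $w_s$ is infinity superharmonic on the whole cylinder. Hence $\min_yw_s(x,y)$ is concave in $x$. It is at least $-\frac12$ at $x=0$ and at most $0$ at $x=1$, and therefore $t_s\le\frac12$.
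\end{proof}

\begin{definition}
An \emph{amplifier} of \emph{ratio} $N$ and \emph{loss} $\ep$ is a symmetric layer of type $(N,1)\to(\lambda Nt,t)$, where $t\in[t_0/2,\frac12]$ and $1\le\lambda\le e^\ep$.
\end{definition}

The ratio of a ridge or an amplifier can always be lowered, by multiplying $u$ by a constant. The following lemma is the main step. Its losses are summable because $t_s$ is monotone and bounded.

\begin{lem}\label{lem:amp}
There are universal constants $C_1,C_2\ge1$ with the following property. Let $h$ be small with $1/(4h)\in\Z$, let $k\ge\max\{s_0,\log(1/h)\}$ be an integer, and put
\[
\ep_k=C_1h\,(t_{k+1}-t_k+k^{-2}).
\]
If there is a ridge of ratio $N\in[1,1+h]$, depth $\kappa\le e^{-C_1k}$ and size at most $K$, then there is an amplifier of ratio $Ne^{-\ep_k}$, loss $\ep_k$ and size at most $C_hK^{C_2}$.
\end{lem}

\begin{proof}
\emph{Step 1: parameters.} Divide $[k,k+1]$ into intervals of length $4h$. One of them, $[s,s+4h]$, satisfies $t_{s+4h}-t_s\le4h(t_{k+1}-t_k)$. Write $w,q,t$ for the objects of Lemma~\ref{lem:family} at $s$, and $w',q',t'$ for those at $s+4h$. Let $\sigma=e^{-s-4h}$, and pick $z_0$ with $q'(z_0)=\sigma$. Then $q\ge q'\ge\sigma$ and $q\ge e^{4h}\sigma$.

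Let $\rho=c\,h(h\sigma)^{1/\alpha}$ and $\rho_0=10\rho/h$. By \eqref{eq:bdry},
\begin{equation}\label{eq:near}
\begin{gathered}
w\le w'\le-\sigma d/2\quad\text{for }0\le d\le\rho_0,\\
w'\ge-e^h\sigma|z-z_0|\quad\text{and}\quad q'\le e^h\sigma\quad\text{in }\bar B(z_0,\rho_0).
\end{gathered}
\end{equation}
Put $\ep=h/k^2$, $\tau=c\rho^2$, $\mu=\sigma\tau^4/400$ and $\kappa_1=\mu/30$. All these numbers are at least $e^{-Ck}$. Using Fej\'er means, choose a trigonometric polynomial $Q$ of degree at most $e^{Ck}$ with $|Q-e^{-\ep}q'|\le\ep\sigma/10$. With $\Lambda=Ne^{-2\ep}$, we have
\begin{equation}\label{eq:gap}
\sigma/2\le Q\le q',\qquad q-Q\ge\ep\sigma/2,\qquad NQ-\Lambda q'\ge\ep\sigma/2.
\end{equation}
Since $1/K\le\kappa\le e^{-C_1k}$, we can fix $C_1$ so that $\deg Q\le K$ and $\kappa\le\min\{\kappa_1/2,\ep\sigma^2/100\}$. Finally, let
\[
\omega=c_hK^{-5},\qquad r=\omega^C,\qquad\beta=\frac{\ep\sigma r}{10K},
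\]
where $C$ is large and the small constant $c_h$ is fixed in Step 4.

\step{Step 2: wrapping the ridge.} Let $(u_*,v_*,f_*)$ be given by Lemma~\ref{lem:bend} for the ridge and $Q,\omega,r$. Let $X=20/(\ep t_0)$. Apply Theorem~\ref{thm:known}(a) in $\{|x|<X+1\}\setminus I$ to get $\hat w$ with $0\le\hat w-w\le\omega r$ and margin $c\,\omega r/X$. Taking the minimum with its reflection, we may assume that $\hat w$ is even in $y$. By \eqref{eq:bdry},
\begin{equation}\label{eq:lin}
|\hat w+qd|,\ |w'+q'd|\le2\omega r\quad\text{for }0\le d\le r.
\end{equation}
Let $v_0=\hat w$ off $I$ and $v_0=\kappa_1d$ on $I$. In $\{|d|\le r\}$ set
\[
u_1=\max\{\Lambda w',\,u_*+\beta\},\qquad v_1=\min\{v_0,\,v_*-\beta\},
\]
and elsewhere set $u_1=\Lambda w'$ and $v_1=v_0$.

At $d=r$ the first entries are selected, by \eqref{eq:bend}, \eqref{eq:gap} and \eqref{eq:lin}. They are also selected at $d=-r$, because there $u_*\le-\sigma r/(2K)+\omega r$ and $v_*\ge-\kappa_1r/2-\omega r$. In $\{|d|\le\omega r\}$, the functions $w',v_0,u_*,v_*$ are all $O(K\omega r)$, which is much smaller than $\beta$. So the second entries are selected on this set, which contains $\partial I$ and the support of $f_*$. Consequently $(u_1,v_1,f_*)$ is a triple, except that $v_1$ has a strict minimum at the center of $I$. Note also that $v_1\le-\beta/2$ in $\{d\le\tau\}$, and that $u_1\le2\beta$ in $\{d\le\rho_0\}$.

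\step{Step 3: removing the minimum.} Let $D$ be the disc with center $z_0/4$ and radius $\varrho=\frac34+\tau$, and let $z_*=(1+\tau)z_0\in\partial D$. By the choice of $\tau$,
\begin{equation}\label{eq:D}
\bar D\cap\{d\ge-\tau\}\subseteq B(z_0,\rho/2).
\end{equation}
Consider the Poisson kernel $p=\re\Xi$ of $D$, where $\Xi=2\varrho z_0/(z_*-z)-1$. In $D$ we have
\[
0<p\le\frac{2\varrho}{|z-z_*|},\qquad|\Xi'|\ge\tfrac12,\qquad p\,|\Xi''|\le2|\Xi'|^2.
\]
Hence $\Delta_\infty(p^3)=27p^5(p\Delta_\infty p+2|Dp|^4)\ge0$.

Let $v_2=\min\{v_1,-\mu p^3\}$ in $D\cap\{d<\tau/2\}$, and $v_2=v_1$ elsewhere. The first entry is selected on the boundary of this region. Indeed, $v_1<0=p$ on the part lying in $\partial D$. On the part where $d=\tau/2$, we have $\mu p^3\le64\mu/\tau^3<\sigma\tau/5\le-v_1$ by \eqref{eq:near}. The second entry is selected at the center of $I$, since $p(0)\ge\frac13$. Wherever it is selected we have $\mu p^3\ge\beta/2$, so its gradient is at least $c_hK^{-C}$.

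Let $\chi$ be a cutoff vanishing on $B(z_0,\rho/2)$ and equal to $1$ off $B(z_0,\rho)$. By \eqref{eq:D}, $v_2$ is everywhere a supersolution for $\chi f_*$, with margin $c_hK^{-C}$. However, $u_1$ is now known to be a subsolution only off $\bar B(z_0,\rho)$.

\step{Step 4: repairing the subsolution.} Choose $z'\in\partial I$ with $|z'-z_0|=\rho$, and put $q_1=q(z')$ and $Q_1=Q(z')$. By \eqref{eq:near}, $b:=Q_1/q_1\le e^{-3h}$. Let
\[
d_1=\frac{\beta}{q_1-Q_1}\in[\beta,r/10],\qquad z_1=(1+d_1)z'.
\]
The disc $B(z_1,d_1/2)$ meets neither $D$ nor the support of $f_*$. Parametrize it by $z=z_1-\frac12d_1z'\zeta$ with $|\zeta|\le1$. Then \eqref{eq:bend} and \eqref{eq:lin} give
\begin{equation}\label{eq:kink}
\frac{v_2+q_1d_1}{q_1d_1/2}=\min\{\re\zeta,\ b\re\zeta\}+O(K^2\omega).
\end{equation}
The minimum on the right lies between $-|\zeta|$ and $\varphi(\zeta)=e^{-h/2}\re\zeta-\frac h4(\re\zeta)^2$.

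Apply Lemma~\ref{lem:peak} to $\varphi$ on the unit disc, with $\delta=e^{-h}$. We get $\ep_h$, a radius $r_h\le\ep_h/4$ and a function $T$, all depending only on $h$. Fix the constant $c_h$ in $\omega$ so that the error in \eqref{eq:kink} is below $\ep_h/4$. Let $v$ be the minimum of $v_2$ and $-q_1d_1+\frac12q_1d_1T(\zeta)$ in this disc, and let $v=v_2$ elsewhere. The first entry is selected for $|\zeta|=1$ and the second for $|\zeta|\le r_h$. So $v$ is a supersolution for
\[
f=\chi f_*+\delta_1^\gamma f_{r_1}(\cdot-z_1),\qquad\text{where }\ \delta_1=e^{-h}q_1\ge e^{3h}\sigma,\quad r_1=r_hd_1/2 .
\]

The function $u_2=\delta_1\big(3\rho+\Gamma_{r_1}(\cdot-z_1)\big)$ is a subsolution for $f$. On $\bar B(z_0,\rho)$ we have $u_2\ge\sigma\rho/2>u_1$. On $\partial B(z_0,\rho_0)$, \eqref{eq:near} gives
\[
u_2\le-e^{3h}(1-h/2)\sigma\rho_0<-e^{2h}\sigma\rho_0\le\Lambda w'\le u_1.
\]
Let $u=\max\{u_1,u_2\}$ in $B(z_0,\rho_0)$, and $u=u_1$ elsewhere. Then $(u,v,f)$ is a triple in $\{|x|<X+1\}$.

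\step{Step 5: the ends.} For $2\le|x|\le X$, the functions $u$ and $v$ are within $2$ of $\Lambda\min\{x,t'x\}$ and $\min\{x,tx\}$, respectively. By the choice of $X$, we can pass in these slabs, by maxima for $u$ and minima for $v$, to affine functions of $x$. We take slopes $(\Lambda e^{-\ep},e^\ep)$ on the left and $(\Lambda e^\ep t',e^{-\ep}t)$ on the right.

The resulting functions are even about $y=\frac32$ near that line. After translating, rescaling and normalizing, we have an amplifier of ratio $Ne^{-4\ep}$ and loss $4\ep+\log(t'/t)$. This loss is at most $\ep_k$ if $C_1$ is large. Every Lipschitz constant, width, reciprocal slope and reciprocal margin used above is at most $C_hK^C$, with a universal exponent.
\end{proof}

Amplifiers can in turn be stacked to form ridges of smaller depth, and this closes the induction.

\begin{lem}\label{lem:induct}
There are $N_\infty>1$, an integer $k_1$ and a summable sequence $\ep_k\ge ck^{-2}$ such that, for every $k\ge k_1$, there is an amplifier of ratio $N_\infty$, loss $\ep_k$ and size at most $e^{Ck}$.
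\end{lem}

\begin{proof}
Fix integers $B\ge2C_2$ and $M$ with $2^{-M}\le e^{-C_1B}$. Let $k_1=\lceil\log(1/h)\rceil$, and let $\ep_k$ be as in Lemma~\ref{lem:amp}. We fix $h$, with $1/(4h)\in\Z$, so small that three conditions hold:
\begin{itemize}
\item $k_1\ge s_0$;
\item the ridge of Lemma~\ref{lem:seed} has depth at most $e^{-C_1Bk_1}$;
\item $(M+1)\sum_{k\ge k_1}\ep_k\le h/4$.
\end{itemize}
The last is possible because $h^{-1}\sum_{k\ge k_1}\ep_k$ is a tail of a convergent series that does not depend on $h$. Put $N_{k_1-1}=1+h$ and $N_k=N_{k-1}e^{-(M+1)\ep_k}$. Then $N_\infty:=\lim N_k>1$.

We construct by induction an amplifier $\mathcal L_k$ of ratio $N_ke^{M\ep_k}$ and loss $\ep_k$. Let $j=\lfloor k/B\rfloor<k$. Starting from the ratio $N_{k-1}$, stack $M$ copies of each of $\mathcal L_j,\mathcal L_{j-1},\dots,\mathcal L_{k_1}$ (none if $j<k_1$), and then the ridge of Lemma~\ref{lem:seed}. The ratio is at most $N_i$ on entering the copies of $\mathcal L_i$, and at most $N_{i-1}$ on leaving them. So the slopes can be matched at every stage. We obtain a ridge of ratio $N_{k-1}$ and depth at most $e^{-C_1B(j+1)}\le e^{-C_1k}$. Lemma~\ref{lem:amp} now produces $\mathcal L_k$.

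If $K_i$ bounds the size of $\mathcal L_i$, then this ridge has size at most $C_he^{Ck}\max_{i\le j}K_i$, where an empty maximum is $1$. Thus
\[
\log K_k\le C_hk+C_2\max_{i\le k/B}\log K_i .
\]
Since $B\ge2C_2$, induction gives $\log K_k\le2C_hk$. As $h$ is now fixed, the lemma follows.
\end{proof}

\begin{mainthm}
Let $n\ge2$, let $\gamma\in\{1,3\}$, and let $B$ be the unit ball of $\R^n$. There exist $f\in C^\infty(\R^n)$, with $f(0)=0$ and $f>0$ elsewhere, and $u,v\in C(\bar B)$ such that
\[
\A u\le f\le\A v\ \text{ in }B,\qquad u=v=0\ \text{ on }\partial B,\qquad u(0)>v(0).
\]
Moreover, for each $c\in[v(0),u(0)]$, the problem $\A w=f$ in $B$, $w=0$ on $\partial B$, has a viscosity solution $w\in C(\bar B)$ with $w(0)=c$.
\end{mainthm}

\begin{proof}
\emph{Step 1: a triple in the punctured disc.} Fix $N\in(1,N_\infty)$. Choose integers $1\le M_k\le k$ with $M_k\to\infty$ and $\sum M_k\ep_k<\infty$. Take $k_2\ge k_1$ so large that
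\[
N\exp\Big(\sum_{k\ge k_2}(M_k+4)\ep_k\Big)\le N_\infty .
\]
For $|z|\ge\frac32 2^{-k_2}$ put $u=N(1-|z|)$, $v=1-|z|$ and $f=0$. We proceed inward through the annuli $S_k=\{\frac34 2^{-k}\le|z|\le\frac32 2^{-k}\}$.

Suppose that near the outer boundary of $S_k$, the functions $u$ and $v$ equal $-a_k|z|$ and $-b_k|z|$ up to constants. Stack $M_k$ copies of the $k$th amplifier of Lemma~\ref{lem:induct}, starting from the ratio $e^{2\ep_k}a_k/b_k$. This is a symmetric layer of size at most $e^{Ck}$. Apply Lemma~\ref{lem:bend} with $Q\equiv1$ and with $\omega,r$ of the form $e^{-Ck}$. Shrink the result to the circle $|z|=2^{-k}$, and multiply it so that its outer slopes in \eqref{eq:bend} are $(e^{\ep_k}a_k,e^{-\ep_k}b_k)$. Call its inner slopes $(a',b')$, and put $(a_{k+1},b_{k+1})=(e^{\ep_k}a',e^{-\ep_k}b')$.

Moving inward, the slope of $u$ increases and that of $v$ decreases at each of the two junctions, by a factor $e^{\ep_k}$. We take $\omega$ much smaller than $\ep_kb'/b_k$. By \eqref{eq:bend} we can then add constants and pass, by maxima for $u$ and minima for $v$, from the outer cones to the wrapped layer, and from there to cones with slopes $(a_{k+1},b_{k+1})$. Both passages take place where $f=0$. The ratio $a_k/b_k$ grows by a factor between $1$ and $e^{(M_k+4)\ep_k}$, so the construction never stops.

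We have $e^{-Ck}\le b_{k+1}/b_k\le2^{-M_k}$. Hence $b_k$ decays faster than any exponential. On $S_k$, the triple $(u/b_k,v/b_k,f/b_k^\gamma)$ has size at most $e^{Ck}$, and by \eqref{eq:bend} the oscillations of $u$ and $v$ are at most $C2^{-k}b_k$. So $u$ and $v$ extend continuously to the origin, and
\begin{equation}\label{eq:flat}
|u-u(0)|+|v-v(0)|=O(|z|^m)\quad\text{for every }m.
\end{equation}
Also $u(0)=N+O(2^{-k_2})$ and $v(0)=1+O(2^{-k_2})$. Thus $u(0)>v(0)$ if $k_2$ is large.

\step{Step 2: a strict inequality.} Choose smooth concave functions $g_k$ with $g_k(0)=0$, $0\le g_k'\le2^{-k}$, and $g_k''\le-c/b_k$ on $v(S_k)$. Choose one more such function which is strictly concave on $[0,1]$. Replace $v$ by $v+\ep\sum g_k(v)$, with $\ep>0$ so small that still $u(0)>v(0)$. This preserves \eqref{eq:flat} and the boundary values. Apply \eqref{eq:chain} to the partial sums and pass to the limit. The margin then gives
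\begin{equation}\label{eq:strict}
\A v\ge f+\mu_k\ \text{ near }S_k,\qquad\mu_k=b_k^\gamma e^{-Ck}.
\end{equation}
In the outer region, $\A v$ is bounded below by a positive constant.

\step{Step 3: higher dimensions.} Near the punctured $x$-axis, $u,v,f$ are even in $y$. For $(x_1,x')\in\R\times\R^{n-1}$, evaluate them at $(x_1,|x'|)$. The inequality $\A u\le f$ and \eqref{eq:strict} persist away from the origin. To see this, restrict a test function to a plane containing the axis, the point of contact and the gradient there. Such a plane exists by rotational invariance.

\step{Step 4: smoothing $f$.} On $S_k$, both $f$ and its Lipschitz constant are at most $b_k^\gamma e^{Ck}$. Mollify $f$ there at scale $e^{-Ck}$, add a constant of size $b_k^\gamma e^{-Ck}$, and patch by a dyadic partition of unity. This gives a smooth $\tilde f$ on $\R^n\setminus\{0\}$ with $f<\tilde f<f+\mu_k$ on $S_k$, equal to a small positive constant in the outer region and beyond. On $S_k$ we have $|D^m\tilde f|\le C_mb_k^\gamma e^{C_mk}$, which tends to $0$ for each $m$. So $\tilde f$ extends smoothly by $\tilde f(0)=0$. We rename it $f$.

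Now $\A u\le f\le\A v$ in $B\setminus\{0\}$. By \eqref{eq:flat}, a test function touching $u$ from above at $0$ has zero gradient and nonnegative Hessian. One touching $v$ from below has zero gradient and nonpositive Hessian. Since $f(0)=0$, both inequalities hold at the origin too.

\step{Step 5: solutions.} Let $c\in[v(0),u(0)]$. By Theorem~\ref{thm:known}(d) there is a solution $w$ in $B\setminus\{0\}$ with $w=0$ on $\partial B$ and $w(0)=c$, and
\[
u-u(0)\le w-c\le v-v(0).
\]
Thus $w-c$ vanishes to infinite order at $0$. As in Step 4, $w$ solves the equation in all of $B$.
\end{proof}

\begin{furtherremarks}
The hypothesis $f>0$ of \cite{PSSW,LW1,LW2} therefore cannot be relaxed at even one interior point. Changing signs gives the same conclusion for $f\le0$. The restriction $n\ge2$ is necessary, since in one dimension \eqref{eq:pde} reduces to $-((u')^\gamma)'=\gamma f$. For $\gamma=1$, the theorem also shows that uniqueness for the finite difference equation of \cite{AS2} with $f\ge0$ does not survive the limit of small step size, and that the exceptional set in the generic uniqueness theorem of that paper can contain smooth nonnegative sources.

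Several ingredients are borrowed. The auxiliary equation in Theorem~\ref{thm:known}(a), and its use with a concave change of variable to produce strict supersolutions, are Jensen's \cite{J}. The valleys of order $\frac43$ in Lemma~\ref{lem:seed} are modeled on Aronsson's singular solutions \cite{A}. In Lemma~\ref{lem:free} a concentrated source acts as a pointwise lower bound on the slope, much as in the gradient constraint problems of \cite{JPR}. Extension by rotation is treated for infinity harmonic functions in \cite{G}.

Our source vanishes to infinite order at the origin. We do not know whether comparison holds for every real analytic $f\ge0$.
\end{furtherremarks}

\end{document}
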